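\documentclass[a4paper]{article}
\usepackage{amsthm,amssymb,amsmath,enumerate}

\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}

\newcommand\td{\operatorname{td}}
\newcommand\Sh{\mathcal S}
\newcommand\B{\mathcal B}
\newcommand\val[1]{\lVert #1\rVert}
\newcommand\sub{\subseteq}
\newcommand\sm{\smallsetminus}

\title{Tree-depth and its dual witnesses:\\ the exponent is quadratic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
Like tree-width and branch-width, tree-depth obeys an exact duality theorem. We determine what it costs to decide on which side of this duality a graph lies. Assuming the Exponential Time Hypothesis, no algorithm decides in time $2^{o(k^2)}n^{O(1)}$ whether an $n$-vertex graph has tree-depth at most~$k$. This matches the $2^{O(k^2)}n$ algorithm known since 2014. Without any hypothesis, we show that the dual objects, shelters, may need $2^{\Omega(k^2)}$ sets.

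The quadratic exponent is the price of exactness alone. We approximate tree-depth within a factor of $1+\varepsilon$ in time $2^{O(k\log k+k/\varepsilon)}n^2$.
\end{abstract}

\section{Introduction}\label{sec:intro}

The classical width parameters of graphs come with duality theorems: a graph either has a decomposition of small width, or it contains a witness that rules out every such decomposition. Diestel and Oum~\cite{DO} derived many of these theorems from a single abstract one. They stress that such theorems supply certificates that can be checked, and they pose the problem of exploring the duality algorithmically, expecting the answer to vary with the parameter.

How hard is it, then, to find out which of the two alternatives holds? For width~$k$ and $n$ vertices, the best published exact algorithms all take time $2^{O(k^2)}n^{O(1)}$. This is so for tree-width~\cite{KL}, for path-width~\cite{Furer}, for the branch-width of a connectivity function~\cite{KO}, and for tree-depth~\cite{RRSS}. As far as we know, no lower bound beyond $2^{\Omega(k)}$ has been proved for any of them. In this paper we settle the question for tree-depth.

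The tree-depth of a graph is the number of rounds needed to delete it if, in each round, we may delete one vertex from every component. Its dual objects are the \emph{shelters} of Giannopoulou, Hunter and Thilikos~\cite{GHT}. The $2^{O(k^2)}n$ algorithm is due to Reidl, Rossmanith, S\'anchez Villaamil and Sikdar~\cite{RRSS}, and Nadara, Pilipczuk and Smulewicz~\cite{NPS} reached the same exponent in polynomial space. Whether the exponent can be lowered, at least if one accepts a constant-factor approximation, has remained open; see~\cite{RRSS,NPS,BNS}. Bonnet, Neuen and Soko\l owski~\cite{BNS} showed that the Exponential Time Hypothesis (ETH) excludes time $2^{o(n)}$, and hence time $2^{o(k)}n^{O(1)}$. In polynomial time, tree-depth can be approximated within a factor of $O(k\log^{3/2}k)$~\cite{CNP}, but Bonnet~\cite{Bonnet} has recently shown that every constant factor is NP-hard.

Our main result, Theorem~\ref{thm:eth}, is that the quadratic exponent is necessary: \emph{unless ETH fails, tree-depth at most~$k$ cannot be decided in time $2^{o(k^2)}n^{O(1)}$, nor even in time $2^{o(k^2)}n^{o(k)}$.} So the algorithms of~\cite{RRSS,NPS} are optimal up to the constant in the exponent.

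The same construction gives an unconditional statement about the dual side. Grohe and Marx~\cite{GM} proved that brambles witnessing tree-width~$k$ may need $2^{\Omega(k)}$ sets. We show in Theorem~\ref{thm:shelter} that \emph{shelters witnessing tree-depth~$k$ may need $2^{\Omega(k^2)}$ sets.}

Our third result, Theorem~\ref{thm:approx}, is that the barrier disappears if we allow a small error: \emph{in time $2^{O(k\log k+k/\varepsilon)}n^2$ we can either find a decomposition of depth at most $(1+\varepsilon)k$ or establish that the tree-depth exceeds~$k$.} To our knowledge, no constant-factor approximation in time $2^{o(k^2)}n^{O(1)}$ was known before.

Let us explain where the $k^2$ comes from. Join two vertices, or `hubs', by a path of length about~$2^k$. Cutting this path takes a single round, but the place of the cut encodes $k$ bits. Each hub is left with a piece of the path, and the binary digits of the length of this piece say in which later rounds the hub has to attend to it. Thus the pieces meeting at one hub can be compared digit by digit. Now a $k\times k$ grid of hubs can be taken apart in $O(k)$ rounds, while its $k$ rows together carry $k^2$ bits. This is enough to encode a formula with $\Omega(k^2)$ clauses in a graph of tree-depth~$O(k)$ with $2^{O(k)}$ vertices. The graph is exponentially large in~$k$, but subexponential in the size of the formula.

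Two of these ingredients have precedents. Treating sets of rounds as binary numbers is familiar from algorithms that rank trees~\cite{Schaffer}. Sending values along the rows and columns of a grid is the idea behind Marx's tiling reductions~\cite{Marx}.

\medbreak

Section~\ref{sec:def} contains the definitions and the duality theorem for tree-depth. In Section~\ref{sec:boards} we recast satisfiability as the problem of balancing a network, and in Section~\ref{sec:graphs} we turn such networks into graphs. The two lower bounds follow in Sections \ref{sec:eth} and~\ref{sec:shelters}. Section~\ref{sec:approx}, which needs only Section~\ref{sec:def}, gives the approximation scheme. Section~\ref{sec:further} says what is left open.

\section{Elimination forests, schedules and shelters}\label{sec:def}

Graphs are finite and simple. In a rooted forest, every vertex counts as its own ancestor and descendant. The \emph{depth} of a vertex is the number of its ancestors, and the depth of the forest is the greatest depth of a vertex.

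An \emph{elimination forest} of a graph $G$ is a rooted forest on $V(G)$ in which, for every edge of~$G$, one end is an ancestor of the other. The \emph{tree-depth} $\td(G)$ is the least depth of such a forest. Restricting the ancestor relation to a set of vertices gives an elimination forest of the subgraph it induces. If $C\sub V(G)$ is non-empty and connected in~$G$, then a vertex of $C$ of least depth is an ancestor of all the vertices in~$C$. We call it the \emph{top} of~$C$ in that forest.

A \emph{schedule} for $G$ deletes the vertices of $G$ in rounds $1,2,\dots$, so that each round deletes at most one vertex from each component of the graph present at the start of that round.

\begin{LEM}\label{lem:schedule}
Given an elimination forest, deleting the vertices of depth~$r$ in round~$r$ is a schedule. The least number of rounds in a schedule for $G$ is~$\td(G)$.
\end{LEM}

\begin{proof}
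In a component of the graph on the vertices of depth at least~$r$, only the top can have depth~$r$. Conversely, given a schedule, make the first deleted vertex of each component a root, and continue recursively in what remains of that component. This gives an elimination forest in which a vertex deleted in round~$r$ has depth at most~$r$.
\end{proof}

Deadlines can be imposed on a schedule by attaching cliques. Given a graph~$L$, an integer~$D$ and a map $d\colon V(L)\to\{1,\dots,D\}$, let $L^+$ arise from $L$ by adding, for every $v\in V(L)$, a new clique $K_v$ of $D-d(v)$ vertices, all adjacent to~$v$. A schedule for $L$ is \emph{punctual} if it deletes every $v$ in round $d(v)$ or earlier.

\begin{LEM}\label{lem:deadlines}
Every punctual schedule for $L$ extends to a schedule for $L^+$ with at most $D$ rounds. If $\td(L^+)\le D$, then $L$ has a punctual schedule.
\end{LEM}

\begin{proof}
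For the first statement, delete $K_v$ in rounds $d(v)+1,\dots,D$, when it is a component of its own. For the second, take an elimination forest of $L^+$ of depth at most~$D$. The clique $K_v\cup\{v\}$ has a vertex that is a descendant of all its vertices. The ancestors of that vertex include $K_v$ and all the ancestors of~$v$. So $v$ has at most $d(v)$ ancestors in~$V(L)$. Restrict the forest to~$V(L)$ and apply Lemma~\ref{lem:schedule}.
\end{proof}

We use the following layered form of the dual objects from~\cite{GHT}. A \emph{shelter of order~$k$} in $G$ is a sequence $\Sh_1,\dots,\Sh_k$ of non-empty families of non-empty connected vertex sets such that, whenever $i\ge2$, $S\in\Sh_i$ and $v\in V(G)$, some set in $\Sh_{i-1}$ is contained in $S\sm\{v\}$. Its \emph{size} is $|\Sh_1\cup\dots\cup\Sh_k|$. Induction on~$i$ shows that
\begin{equation}\label{eq:shelter}
\td(G[S])\ge i\quad\text{for all } S\in\Sh_i.
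\end{equation}
Conversely, if $\td(G)\ge k$, we obtain a shelter of order~$k$ by letting $\Sh_{k-j}$ consist of the vertex sets of those components of the graphs $G-X$ with $|X|\le j$ whose tree-depth is at least $k-j$. This shelter has size $|V(G)|^{O(k)}$. Thus:

\begin{THM}[Duality theorem for tree-depth~\cite{GHT}]\label{thm:duality}
A graph has a shelter of order~$k\ge1$ if and only if it has no elimination forest of depth less than~$k$.
\end{THM}

\section{Satisfiability as a balancing problem}\label{sec:boards}

Let $q=2^p$ with $p\ge1$. We call $0,\dots,q-1$ the \emph{row slots} and $q,\dots,2q-1$ the \emph{column slots}. A \emph{board of order~$q$} has $q$ \emph{rows} and $q$ \emph{columns}, each indexed by $0,\dots,q-1$ and taken modulo~$q$. Every row has one \emph{bit} for each row slot, and every column has one bit for each column slot. In addition, the board specifies
\begin{itemize}\itemsep0pt
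\item pairwise disjoint \emph{blocks}, each a non-empty set of bits with consecutive slots from a single row or a single column;
\item \emph{conflicts}, each a pair of a row bit and a column bit, such that the conflicts between any one row and any one column are pairwise disjoint.
\end{itemize}
The bits of row~$0$ and of column~$0$ lie in no block or conflict. A \emph{solution} is a set of bits that meets every block and contains no conflict.

\begin{LEM}\label{lem:sat}
Given a 3-CNF formula with $m$ clauses, we can construct in polynomial time a board of order $O(\sqrt m)$ that has a solution if and only if the formula is satisfiable.
\end{LEM}

\begin{proof}
As in~\cite{Tovey}, replace the occurrences of each variable by distinct new variables, tied together by a cycle of implications. This increases $m$ by a factor of at most~$4$. So we may assume that every variable occurs in at most three clauses, and at most once in each.

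Let $s=\lceil\sqrt m\,\rceil$. Each clause shares a variable with at most six others. We can therefore partition the clauses into seven classes, and then into at most $s+7$ groups of size at most~$s$, so that no variable occurs twice in a group. Partition the variables into at most $3s$ groups of size at most~$s$. Let $q$ be the least power of~$2$ with $q\ge3s+8$. Give each group of clauses its own non-zero row, and each group of variables its own non-zero column.

Every clause gets a block in its row, with one bit for each of its literals. Every variable gets a block in its column, with one bit for each truth value. The bit of an occurrence of a literal is in conflict with the bit of the truth value that falsifies it. Since no variable occurs twice in a row, this is a board.

A satisfying assignment yields a solution: take the bits of its truth values and of the literals it makes true. Conversely, given a solution, assign to each variable a value whose bit is in the solution. Every clause has a literal whose bit is in the solution. The value falsifying this literal is not, so the literal is true.
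\end{proof}

The \emph{network} of a board is a directed multigraph, whose vertices we call \emph{hubs} and whose edges we call \emph{wires}. Every wire $e$ \emph{carries} a non-empty set $I_e$ of slots, and some subsets of $I_e$ are \emph{admissible} for~$e$. There are three kinds of wire:
\begin{itemize}\itemsep0pt
\item a \emph{plain wire} carries an interval of slots, and all its subsets are admissible;
\item a \emph{block wire} carries an interval, and its non-empty subsets are admissible;
\item a \emph{conflict wire} carries two slots, and the proper subsets are admissible.
\end{itemize}

For every row $i$ and column~$j$ there are two hubs $A_{i,j}$ and $B_{i,j}$, which form the \emph{cell} $(i,j)$. A plain wire carrying all the row slots runs from $B_{i,j}$ to $A_{i,j+1}$; this is a \emph{row wire} of row~$i$. A plain wire carrying all the column slots runs from $B_{i,j}$ to $A_{i+1,j}$. All other wires run inside a cell, from $A_{i,j}$ to~$B_{i,j}$, as follows. Every block of row~$i$ has a block wire in cell~$(i,0)$. Every block of column~$j$ has a block wire in cell~$(0,j)$. Every conflict between row~$i$ and column~$j$ has a conflict wire in cell~$(i,j)$. Each of these wires carries the slots of its block or conflict, so within one cell they carry disjoint sets. Every slot not yet carried inside a cell gets a plain wire there that carries just this slot. Thus:
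\begin{equation}\label{eq:inout}
\begin{minipage}{.8\textwidth}\em
At every hub, each slot is carried by exactly one incoming wire and exactly one outgoing wire.
\end{minipage}
\end{equation}

A \emph{choice} assigns to every wire $e$ an admissible set~$x_e$. We say that the tail of $e$ \emph{receives} the slots in~$x_e$, and that its head receives those in $I_e\sm x_e$. The choice is \emph{balanced} if every hub receives every slot exactly once.

\begin{LEM}\label{lem:balanced}
The balanced choices correspond bijectively to the solutions of the board. If $e$ is a row wire of row~$i$, then $x_e$ consists of the slots of those bits of row~$i$ that lie in the corresponding solution.
\end{LEM}

\begin{proof}
The wires carrying a slot $t$ form $q$ disjoint directed cycles, one for each bit with slot~$t$. Let $e,e'$ be consecutive wires on such a cycle. The hub between them receives $t$ exactly once if and only if $t$ lies in both or neither of $x_e$ and~$x_{e'}$. So a family of arbitrary sets $x_e\sub I_e$ gives every hub every slot once if and only if it comes from a set $Z$ of bits, namely those whose slot lies in $x_e$ all along their cycle. The wire of a block or conflict lies on the cycles of its bits. Hence all the $x_e$ are admissible if and only if $Z$ is a solution.
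\end{proof}

\section{From networks to graphs}\label{sec:graphs}

Fix a board $\B$ of order $q=2^p$, and let $h=2q$ be the number of slots. For a set $x$ of slots write $\val x=\sum_{t\in x}2^t$. We shall define a set of \emph{nodes}, which includes the hubs, and a collection of \emph{jobs}. Each job is a non-empty set of nodes and has a deadline; different jobs may be the same set. The graph $L$ will have the jobs as its vertices, two being adjacent if they share a node. There are two kinds of job, \emph{edges} and \emph{guards}.

\medbreak

To define the edges, replace each wire $e$, from $u$ to~$v$ say, by a path $u\,n_1\dots n_z\,v$, its \emph{spine}. Make each $n_i$ the first node of a further path, its \emph{bead}. The \emph{size} of a bead is its number of nodes, including~$n_i$. All these nodes other than $u$ and~$v$ are new. The details depend on the kind of wire.
\begin{itemize}\itemsep0pt
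\item A plain wire carrying $\{a,\dots,b-1\}$ has $z=2^{b-a}-1$ beads of size~$2^a$. All edges of its spine are \emph{free}.
\item A block wire is built in the same way, except that $un_1$ is not free. We call $n_1$ an \emph{anchor} of~$u$.
\item A conflict wire carrying $a<b$ has three beads, of sizes $2^a$, $2^b-2^a$ and~$2^a$. All edges of its spine are free except~$n_3v$. We call $n_3$ an anchor of~$v$.
\end{itemize}
Edges inside beads are not free. In each case the beads of $e$ have $\val{I_e}$ nodes in total. Moreover, the free edges of $e$ correspond bijectively to its admissible sets: deleting the free edge that \emph{represents}~$x$ leaves $\val x$ of these nodes attached to the tail and $\val{I_e\sm x}$ attached to the head. By~\eqref{eq:inout}, the total number of nodes is
\begin{equation}\label{eq:count}
2q^2+2q^2(2^h-1)=2q^2\cdot2^h.
\end{equation}

To define the guards, we arrange the hubs in a hierarchy of \emph{regions}. The only region of \emph{level}~$0$ consists of all the hubs. For $0\le i<2p$, a region of level~$i$ is a rectangle of cells. We divide it into two equal rectangles, its \emph{halves}, by halving its interval of columns if $i$ is even and its interval of rows if $i$ is odd. These halves are the regions of level $i+1$. The regions of level~$2p$ are the cells. Their halves, the regions of level $2p+1$, are the single hubs.

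A wire \emph{crosses} a region $R$ if it has one end in each half of~$R$. Let $w(R)$ be the number of such wires. If $R$ has level $i\le2p$, then $1\le w(R)\le w_i$, where
\[
w_i=2q\cdot2^{-\lfloor i/2\rfloor}\quad(i<2p)\qquad\text{and}\qquad w_{2p}=h.
\]
Indeed, when we halve the columns of a rectangle, each of its rows has at most two crossing wires, and likewise when we halve its rows. Put
\[
d_0=0,\qquad d_{i+1}=d_i+2w_i+1\quad(0\le i\le2p),\qquad D=d_{2p+1}+h.
\]
These numbers depend only on~$q$. As $\sum_i w_i\le10q$, we have $2q\le D\le24q$.

Let $R$ be a region of level $i\le 2p$, and let $g(R)=2w_i+1-w(R)$. Then
\begin{equation}\label{eq:g}
g(R)>w(R)\qquad\text{and}\qquad w(R)+g(R)=d_{i+1}-d_i.
\end{equation}
Each half of $R$ gets $g(R)$ guards. Each of these consists of all the hubs in that half together with all their anchors, and has deadline~$d_{i+1}$. All edges have deadline~$D$. This defines $L$ and its deadlines, and we let
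\[
G(\B):=L^+.
\]

Call a set of jobs \emph{regular of level~$i$} if it consists of all the guards of the regions of levels $1,\dots,i$, together with exactly one free edge from each wire whose ends lie in different regions of level~$i$. Suppose such a set has been deleted. Then every remaining job \emph{belongs to} exactly one region $R$ of level~$i$: it is either a guard of a proper subregion of~$R$, or an edge on a path of remaining edges that starts at a hub in~$R$. An anchor is joined to its hub by an edge that is not free. Hence jobs belonging to different regions share no node.

\begin{LEM}\label{lem:complete}
For every balanced choice $(x_e)$, the graph $L$ has a punctual schedule. It can be chosen so that its first $2q$ rounds delete just the edges representing the sets $x_e$ on the $2q$ wires that cross the region of level~$0$.
\end{LEM}

\begin{proof}
Suppose that the first $d_i$ rounds have deleted a regular set of level $i\le2p$. We proceed in all the regions $R$ of level~$i$ in parallel. In the next $w(R)$ rounds we delete, one at a time, the edges representing $x_e$ on the wires $e$ crossing~$R$. After this, the jobs on the two sides share no node. In the following $g(R)$ rounds we can thus delete the guards of both halves in parallel. By~\eqref{eq:g}, this meets their deadline and produces a regular set of level $i+1$ after $d_{i+1}$ rounds.

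After round $d_{2p+1}$ only edges remain. They form a forest with one tree for each hub, and we have $h$ rounds left. Call a tree \emph{$t$-perfect} if it has $2^t$ nodes and its edges can be deleted in $t$ rounds, at most one per component and round. A single node is $0$-perfect, and two $t$-perfect trees joined by an edge form a $(t+1)$-perfect tree. In particular, a path with $2^t$ nodes is $t$-perfect.

Suppose that a hub $v$ receives the set $x$ from a wire~$e$. We claim that the beads of $e$ still attached to~$v$ can be grouped into runs of consecutive beads, one for each $t\in x$, so that the run for $t$ forms a $t$-perfect tree and $t$ increases with the distance from~$v$. For a plain wire or block wire with beads of size~$2^a$, take runs of $2^{t-a}$ beads. For a conflict wire, the first and the third bead are $a$-perfect. The middle bead forms, together with either of them, a path with $2^b$ nodes. This covers all cases; when $x=\{a,b\}$, we use the bead next to $v$ for~$a$ and the other two for~$b$.

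As the choice is balanced, the tree at $v$ thus consists of $v$ and one $t$-perfect tree $T_t$ for each slot~$t$. Each $T_t$ is joined by one edge to $v$ or to some $T_{t'}$ with $t'<t$. By induction on~$t$, the hub $v$ together with $T_0,\dots,T_{t-1}$ forms a $t$-perfect tree. So the tree at $v$ is $h$-perfect, and we can finish by round~$D$.
\end{proof}

The guards leave a punctual schedule no freedom in its first $d_{2p+1}$ rounds, apart from the order and the places in which it cuts the wires:

\begin{LEM}\label{lem:forced}
In every punctual schedule for~$L$, and for $0\le i\le2p+1$, the jobs deleted in the first $d_i$ rounds form a regular set of level~$i$.
\end{LEM}

\begin{proof}
This is trivial for $i=0$. Assume it for some $i\le 2p$, and let $R$ be a region of level~$i$. Write $w=w(R)$ and $g=g(R)$, and let $\Gamma_1$ and $\Gamma_2$ be the sets of guards of the two halves of~$R$. Renumber the rounds $d_i+1,\dots,d_{i+1}$ as $1,\dots,w+g$. All $2g$ guards in $\Gamma_1\cup\Gamma_2$ are deleted in these rounds.

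Call a wire crossing $R$ \emph{intact} as long as none of its free edges has been deleted. Initially all $w$ of them are intact. Let $r$ be the first round after which there is no intact wire or one of $\Gamma_1,\Gamma_2$ has been deleted completely. Suppose that, by the end of round~$r$, exactly $j_1$ guards from~$\Gamma_1$ and $j_2$ guards from~$\Gamma_2$ have been deleted, and that $c$ wires have ceased to be intact.

The free edges of an intact wire form a path from a node in the guards of~$\Gamma_1$ to a node in the guards of~$\Gamma_2$. So at the start of each of the rounds $1,\dots,r$, the remaining guards in $\Gamma_1\cup\Gamma_2$ and the free edges of all the intact wires lie in one component of what is left of~$L$. Therefore
\[
j_1+j_2+c\le r.
\]
Each of $\Gamma_1,\Gamma_2$ is a clique in~$L$, and so loses at most one guard per round. Hence $g-j_1\le w+g-r$, that is, $r\le w+j_1$. Similarly, $r\le w+j_2$. Together these inequalities give
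\[
j_2+c\le w\qquad\text{and}\qquad j_1+c\le w.
\]
As $w<g$, neither $\Gamma_1$ nor $\Gamma_2$ is exhausted after round~$r$. So $c=w$ by the choice of~$r$, and then $j_1=j_2=0$ and $r=w$. Consequently, each of the first $w$ rounds deletes a free edge from a different wire crossing~$R$, and each of the other $g$ rounds deletes a guard from~$\Gamma_1$ and a guard from~$\Gamma_2$.

It remains to see that no other job belonging to $R$ is deleted. We use induction on the round. If only the deletions just listed have taken place, then every wire has lost at most one edge. So every remaining job of $R$ contains a hub of~$R$, or is joined to one by remaining edges. It therefore lies in the same component as the remaining guards of $\Gamma_1$ or those of~$\Gamma_2$. In the first $w$ rounds these two components coincide and lose a free edge of an intact wire. In the other rounds each of them loses a guard. Neither can lose a second job.

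Since this holds for all the regions $R$ of level~$i$, the set deleted after $d_{i+1}$ rounds is regular of level $i+1$.
\end{proof}

\begin{THM}[Boards and tree-depth]\label{thm:reduction}
For every board $\B$ of order~$q$, the graph $G(\B)$ has $2^{O(q)}$ vertices and can be constructed in time~$2^{O(q)}$. The following assertions are equivalent, where $2q\le D\le24q$ is as defined above:
\begin{enumerate}[\rm(i)]\itemsep0pt
\item $\B$ has a solution.
\item $L$ has a punctual schedule.
\item $G(\B)$ has tree-depth at most~$D$.
\end{enumerate}
\end{THM}

\begin{proof}
There are $2^{O(q)}$ nodes by~\eqref{eq:count}, and $O(q^3)$ wires and guards. This gives the bounds on size and time.

(ii)$\leftrightarrow$(iii) follows from Lemmas \ref{lem:schedule} and~\ref{lem:deadlines}.

(i)$\to$(ii) follows from Lemmas \ref{lem:balanced} and~\ref{lem:complete}.

(ii)$\to$(i): By Lemma~\ref{lem:forced}, the first $d_{2p+1}$ rounds delete all the guards, one free edge from each wire, and nothing else. Let $x_e$ be the admissible set represented by the edge deleted from~$e$. What remains is a forest on all the nodes, with one tree for each of the $2q^2$ hubs. Its edges are deleted within $h$ rounds. A round at most doubles the number of components into which a tree has fallen, so each tree has at most $2^h$ nodes. By~\eqref{eq:count}, each has exactly $2^h$ nodes.

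Fix a hub, and let $c_t$ be the number of times it receives the slot~$t$. Then $c_t\in\{0,1,2\}$ by~\eqref{eq:inout}. Counting the nodes of its tree, we get
\[
\sum_{t=0}^{h-1}c_t\,2^t=2^h-1.
\]
So $c_0$ is odd, and hence $c_0=1$. Subtracting~$1$, dividing by~$2$ and repeating, we find that $c_t=1$ for all~$t$. Thus $(x_e)$ is balanced, and Lemma~\ref{lem:balanced} yields a solution.
\end{proof}

\section{The cost of exact tree-depth}\label{sec:eth}

By the sparsification lemma of Impagliazzo, Paturi and Zane~\cite{IPZ}, ETH implies that there is a $\gamma>0$ such that no algorithm decides the satisfiability of 3-CNF formulas with $m$ clauses in time $O(2^{\gamma m})$.

\begin{THM}[Tight lower bound for tree-depth]\label{thm:eth}
Assume ETH. Then there is a $\delta>0$ such that no algorithm decides in time $2^{\delta k^2}n^{\delta k+O(1)}$ whether a given $n$-vertex graph has tree-depth at most a given integer~$k$. In particular, this cannot be done in time $2^{o(k^2)}n^{O(1)}$.
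\end{THM}

\begin{proof}
By Lemma~\ref{lem:sat} and Theorem~\ref{thm:reduction}, there is a constant $c$ with the following property. A 3-CNF formula with $m$ clauses can be turned, in time $2^{O(\sqrt m)}$, into an integer $k\le c\sqrt m$ and a graph $G$ with $n\le2^{c\sqrt m}$ vertices, so that the formula is satisfiable if and only if $\td(G)\le k$. An algorithm as in the statement would thus decide satisfiability in time $2^{2\delta c^2m+O(\sqrt m)}$. For $\delta<\gamma/(2c^2)$ this contradicts ETH.
\end{proof}

Our graphs have $k=\Theta(\log n)$. So even for logarithmic depth the problem needs time $n^{\Omega(\log n)}$ under ETH, which is what the obvious exhaustive search achieves.

As the reduction is deterministic, it also constrains every conceivable duality theorem for tree-depth:

\begin{COR}\label{cor:witness}
Suppose that the statement $\td(G)>k$ has, whenever it is true and only then, a witness that can be written down and checked in time $2^{o(k^2)}n^{O(1)}$. Then every unsatisfiable 3-CNF formula with $m$ clauses has a proof of unsatisfiability that can be written down and checked in time~$2^{o(m)}$.\qed
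\end{COR}

The conclusion would refute the nondeterministic version of ETH~\cite{NETH}. For the witnesses of Theorem~\ref{thm:duality} we can do without any hypothesis, as we show next.

\section{The size of shelters}\label{sec:shelters}

\begin{THM}[Large shelters are unavoidable]\label{thm:shelter}
For infinitely many~$k$ there is a graph with $2^{O(k)}$ vertices that has a shelter of order~$k$, but in which every such shelter has size~$2^{\Omega(k^2)}$.
\end{THM}

For graphs with $2^{O(k)}$ vertices this is best possible, by the construction preceding Theorem~\ref{thm:duality}.

\begin{proof}
Let $q\ge2$ be a power of~$2$. For $i=1,\dots,q-1$, let $a_i$ be the bit of row~$i$ with slot~$0$, and let $b_i$ be the bit of column $q-1$ with slot $q+i$. We define three boards of order~$q$.
\begin{itemize}\itemsep0pt
\item $\B_1$ has the blocks $\{a_1\},\dots,\{a_{q-1}\}$ and no conflicts.
\item $\B_2$ has the single block $\{b_1,\dots,b_{q-1}\}$ and the conflicts $\{a_i,b_i\}$.
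\item $\B$ has the blocks and conflicts of both.
\end{itemize}
Clearly $\B$ has no solution. By Theorems \ref{thm:reduction} and~\ref{thm:duality}, the graph $G=G(\B)$ has a shelter of order $k:=D+1$.

The region of level~$0$ has a left half, which contains column~$0$, and a right half, which contains column $q-1$. It is crossed by two row wires from each row. Consider a vector $y=(y_0,\dots,y_{q-1})$ of integers with $0\le y_i<2^q$. On both crossing wires of row~$i$, select the free edge that represents the set $x$ with $\val x=y_i$. Let $X(y)$ be the set of the $2q$ selected edges. Then $G-X(y)$ has two components: $G_1(y)$ on the left and $G_2(y)$ on the right.\footnote{Edges have deadline~$D$, so no cliques are attached to them in~$G$.}

The networks of $\B$ and $\B_1$ differ only inside cells of the right half. So $G_1(y)$ is also the left component of $G(\B_1)-X(y)$. If $y_1,\dots,y_{q-1}$ are all odd, then $\B_1$ has a solution whose bits in row~$i$ are given by the binary digits of~$y_i$. By Lemmas \ref{lem:balanced}, \ref{lem:complete} and~\ref{lem:deadlines}, the graph $G(\B_1)$ then has a schedule with at most $D$ rounds whose first $2q$ rounds delete just~$X(y)$. Hence
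\begin{equation}\label{eq:left}
\td(G_1(y))\le D-2q\quad\text{if $y_1,\dots,y_{q-1}$ are all odd.}
\end{equation}
Similarly, $G_2(y)$ is the right component of $G(\B_2)-X(y)$. If $y_i$ is even for some $i\ge1$, then the row bits given by~$y$, together with~$b_i$, form a solution of~$\B_2$. Hence
\begin{equation}\label{eq:right}
\td(G_2(y))\le D-2q\quad\text{if one of $y_1,\dots,y_{q-1}$ is even.}
\end{equation}

Now let $\Sh_1,\dots,\Sh_k$ be any shelter of order $k$ in~$G$. Let $Y$ be the set of vectors $y$ in which $y_0=0$ and all other entries are odd. Given $y\in Y$, apply the definition of a shelter to the $2q$ vertices in $X(y)$ in turn. This yields a set $S(y)\in\Sh_{k-2q}$ disjoint from~$X(y)$. It is connected, and by~\eqref{eq:shelter} it induces a graph of tree-depth greater than $D-2q$. By~\eqref{eq:left}, it must lie in~$G_2(y)$.

Suppose that $S(y)=S(y')$ for distinct $y,y'\in Y$, with $y_i<y'_i$ say. Let $y''$ arise from $y$ by adding~$1$ to~$y_i$. On both crossing wires of row~$i$, the edge selected for $y''$ lies between those selected for $y$ and~$y'$. On all other crossing wires, $y''$ selects the same edge as~$y$. Therefore
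\[
S(y)\sub V(G_2(y))\cap V(G_2(y'))\sub V(G_2(y'')).
\]
As $y''_i$ is even, this contradicts~\eqref{eq:right}.

So the shelter has at least $|Y|=2^{(q-1)^2}$ sets, while $2q<k\le24q+1$.
\end{proof}

\section{Approximating tree-depth}\label{sec:approx}

A \emph{root path} of a rooted forest is the set of ancestors of one of its vertices. Suppose we have an elimination forest $F$ of depth $O(k)$ and look for a better one,~$F'$. The dynamic programme of Reidl et al.~\cite{RRSS} records, for a root path $P$ of~$F$, the part of $F'$ formed by the ancestors of the vertices in~$P$. This part can have $\Omega(k^2)$ vertices, which is the source of their exponent. We show that at a small cost in depth it can be made linear in~$|P|$, for all $P$ at once. The idea is to follow an optimal forest most of the time, but to take every $\lambda$th step from~$F$.

\begin{LEM}[Interleaving lemma]\label{lem:interleave}
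Let $F$ be any elimination forest of a graph $G$ with $\td(G)\le k$, and let $\lambda\ge2$ be an integer. Then $G$ has an elimination forest $F'$ of depth at most $k+k/(\lambda-1)$ such that, for every root path $P$ of~$F$, the vertices in $P$ have altogether at most $\lambda|P|$ ancestors in~$F'$.
\end{LEM}

\begin{proof}
Let $F^*$ be an elimination forest of depth at most~$k$. In round~$r$, delete from each remaining component its top in~$F$ if $\lambda$ divides~$r$, and its top in $F^*$ otherwise. Let $F'$ be the elimination forest obtained from this schedule as in Lemma~\ref{lem:schedule}. A vertex deleted in round~$r$ has depth $r$ in~$F'$, and its descendants are the vertices of the component from which it was deleted.

Consider a root path of $F'$ with $r$ vertices. At least $r-r/\lambda$ of them were chosen as tops in~$F^*$. Their components are nested, so in $F^*$ each of them is a proper ancestor of the next. Hence $r-r/\lambda\le k$, which is the required bound on the depth.

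Now let $P$ be a root path of~$F$, and let $x$ be an ancestor in $F'$ of some $v\in P$. Suppose that the path from $x$ to $v$ in $F'$ has more than $\lambda$ vertices. Then one of its first $\lambda$ vertices, $y$~say, has a depth divisible by~$\lambda$. So $y$ is the top in $F$ of a set containing~$v$. Thus $y$ is an ancestor of $v$ in~$F$, and $y\in P$. In either case, $x$ is among the $\lambda$ nearest ancestors in $F'$ of some vertex in~$P$. There are at most $\lambda|P|$ such vertices.
\end{proof}

Such a forest can be searched for by the method of~\cite{RRSS}. We include a proof, since we need the running time in terms of the number of ancestors.

\begin{LEM}\label{lem:dp}
Suppose we are given an $n$-vertex graph~$G$, an elimination tree $F$ of $G$ of depth at most~$f$, and integers $D\ge1$ and $M\ge2$. In time $2^{O(M+f\log M)}n$ we can either find an elimination forest of $G$ of depth at most~$D$, or conclude that $G$ has no such forest in which the vertices of every root path of $F$ have altogether at most $M$ ancestors.
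\end{LEM}

\begin{proof}
Let $P$ and $W$ be disjoint sets of vertices. A \emph{partial solution} for $(P,W)$ is a rooted forest of depth at most~$D$ in which the vertices of $P\cup W$ occupy distinct nodes, so that for every edge of $G[P\cup W]$ one end is an ancestor of the other. The other nodes are \emph{blank}. Its \emph{trace} is the subforest formed by the ancestors of the vertices in~$P$, taken up to isomorphism. In the trace, nodes occupied by vertices of $P$ are labelled by these vertices, while nodes occupied by vertices of $W$ are merely \emph{marked}. For $|P|\le f$ there are at most $4^{M+1}2^MM^f$ possible traces with at most $M$ nodes.

We compute tables of such traces by three operations.

\smallskip\noindent\emph{Start.} For $(P,\emptyset)$, list all the traces with at most $M$ nodes. Each is itself a partial solution, so they can be found by enumeration.

\smallskip\noindent\emph{Join.} Suppose we have tables for $(P,W_1)$ and $(P,W_2)$, where $W_1$ and $W_2$ are disjoint and $G$ has no edge between them. Whenever two traces, one from each table, have the same underlying labelled forest and no node is marked in both, enter that forest with both sets of marks in the table for $(P,W_1\cup W_2)$. (The identification of the two forests is unique, as every node has a labelled descendant.) Gluing two corresponding partial solutions along their common trace gives a partial solution for $(P,W_1\cup W_2)$ with the new trace.

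\smallskip\noindent\emph{Forget.} A partial solution for $(P\cup\{u\},W)$ is also one for $(P,W\cup\{u\})$. Its new trace arises from the old by replacing the label $u$ with a mark and removing the nodes that have no labelled descendant. Apply this to every entry of the table.

\smallskip
For a vertex~$u$, let $P_u$ and $W_u$ be its sets of ancestors and descendants in~$F$. Working from the leaves to the root, we compute a table for $(P_u\sm\{u\},W_u)$ as follows. Start with $(P_u,\emptyset)$, join the tables for $(P_u,W_v)$ for the children $v$ of~$u$ one at a time, and forget~$u$. The joins are allowed because $F$ is an elimination tree. This takes $O(n)$ operations in all, each in time $2^{O(M+f\log M)}$.

Every entry is the trace of a partial solution, which we can recover by recording how the entries arose. So if the final table, for $(\emptyset,V(G))$, is non-empty, we suppress the blank nodes of its partial solution and obtain an elimination forest of depth at most~$D$.

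Conversely, let $F'$ be an elimination forest of depth at most~$D$ in which the vertices of every root path of $F$ have at most $M$ ancestors. For each pair $(P,W)$ considered, $F'$ becomes a partial solution if we make the vertices outside $P\cup W$ blank. The traces of these partial solutions have at most $M$ nodes, and they arise from each other by our three operations. So they all appear in the tables, and the final table is non-empty.
\end{proof}

\begin{THM}[Approximation scheme for tree-depth]\label{thm:approx}
There is an algorithm that, given an $n$-vertex graph~$G$, an integer $k\ge1$ and $0<\varepsilon\le1$, runs in time $2^{O(k\log k+k/\varepsilon)}n^2$ and either finds an elimination forest of $G$ of depth at most $(1+\varepsilon)k$ or correctly reports that $\td(G)>k$.
\end{THM}

\begin{proof}
Let $\lambda=1+\lceil1/\varepsilon\rceil$, $D=\lfloor(1+\varepsilon)k\rfloor$, $f=D+1$ and $M=\lambda f$. We use iterative compression~\cite{RSV}. Let $G_i$ be the subgraph induced by the first $i$ vertices of~$G$. Given an elimination forest of $G_{i-1}$ of depth at most~$D$, make the $i$th vertex the parent of all its roots. This gives an elimination tree $F$ of $G_i$ of depth at most~$f$, to which we apply Lemma~\ref{lem:dp}.

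If we obtain an elimination forest of $G_i$ of depth at most~$D$, we continue with~$G_{i+1}$. If not, then $\td(G)\ge\td(G_i)>k$ by Lemma~\ref{lem:interleave}. As $f=O(k)$ and $M=O(k/\varepsilon)$, we have $M+f\log M=O(k\log k+k/\varepsilon)$, and the time bound follows.
\end{proof}

\section{Further questions}\label{sec:further}

For $\varepsilon=1/(k+1)$, Theorem~\ref{thm:approx} is an exact algorithm with exponent $O(k^2)$. By Theorem~\ref{thm:eth}, therefore, the term $k/\varepsilon$ cannot be replaced by one of smaller order throughout the range of~$\varepsilon$, unless ETH fails. At the other end of the range, Bonnet, Neuen and Soko\l owski~\cite{BNS} show under ETH that, for some constants $\varepsilon,c>0$, a $(1+\varepsilon)$-approximation takes time $2^{\Omega(n/\log^c n)}$. So for small fixed $\varepsilon$ our exponent is optimal up to a polylogarithmic factor.

We have not been able to remove the term $k\log k$. It counts the ways in which the vertices of a root path can be placed in a trace. Whether tree-depth has a constant-factor approximation in time $2^{O(k)}n^{O(1)}$ thus remains open.

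Finally, our lower bounds do not carry over as they stand to the parameters treated in~\cite{DO}. There, small width is a condition on the separations around each single node of a tree, and the duality rests on shifting a separation to one of minimum order without violating that condition. Depth, by contrast, accumulates along the tree. All the free edges of a wire are cuts of the same order, and yet moving from one to the next helps one side at the expense of the other. It would be interesting to know for which other dualities this effect forces a quadratic exponent.

\end{document}
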